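# Riccati pairs for the Dirac operator: sharp multipolar Hardy inequalities and the critical nuclear charge

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a generic integral inequality for solutions of Dirac equations, governed by a Riccati-type expression in which an arbitrary distribution of poles enters. It yields the sharp Hardy inequality for the Dirac operator on $\mathbb R^n$, $n\ge3$, with the potential generated by any probability measure. In dimension three we also obtain the sharp inequality with mass. As a consequence, the critical charge of Dirac–Coulomb operators with general charge distribution equals $1$, as conjectured by Esteban, Lewin and Séré; the previous lower bound was $2/(\pi/2+2/\pi)\approx0.906$. We also prove their stronger conjecture, that a point nucleus gives the lowest eigenvalue, for total charges in $[4\sqrt3/7,1]$.

## 1. Introduction

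Two basic expressions of the uncertainty principle in $\mathbb R^3$ are the *Hardy inequality* and the *hydrogen uncertainty principle*,
$$
\int|\nabla u|^2\ge\frac14\int\frac{|u|^2}{|x|^2},\qquad 
\int|\nabla u|^2+\kappa^2\int|u|^2\ge 2\kappa\int\frac{|u|^2}{|x|}\quad(\kappa>0).
$$
Ghoussoub and Moradifam [GM] reduced large families of such inequalities to a linear ODE. Kajántó, Kristály, Peter and Zhao [KKPZ] obtained them, also on Riemannian manifolds, from *Riccati pairs*. In the quadratic case their mechanism is that $\operatorname{div}Z-|Z|^2\ge W$, for a vector field $Z$, implies $\int|\nabla u|^2\ge\int W|u|^2$.

These scalar inequalities can be averaged over the position of the pole. For a Borel probability measure $\mu$ on $\mathbb R^n$, put
$$
V(x)=\int\frac{d\mu(a)}{|x-a|},\qquad Q(x)=\int\frac{d\mu(a)}{|x-a|^2},
$$
so that $V^2\le Q$. Then $|x|^{-2}$ and $|x|^{-1}$ may be replaced above by $Q$ and $V$. In particular, among nuclei of given total charge, a point nucleus binds a non-relativistic electron most strongly.

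The relativistic counterpart is the *Hardy–Dirac inequality*
$$
\int_{\mathbb R^3}\frac{|\sigma\cdot\nabla\varphi|^2}{1+\lambda+\nu V}\,dx+\int_{\mathbb R^3}(1-\lambda-\nu V)|\varphi|^2\,dx\ge0,\qquad\forall\varphi\in C_0^\infty(\mathbb R^3;\mathbb C^2),\tag{HD}
$$
where $\sigma$ denotes the Pauli matrices, $0<\nu\le1$ and $\lambda=\sqrt{1-\nu^2}$. For $\mu=\delta_0$ it is due to Dolbeault, Esteban and Séré [DES]; a direct proof was given by Dolbeault, Esteban, Loss and Vega [DELV]. Here averaging fails: the potential appears in a denominator, and Jensen's inequality goes the wrong way. Non-sharp multipolar versions were obtained by Bosi, Dolbeault and Esteban [BDE].

Inequality (HD) is a lower bound for the min-max level
$$
\lambda_1(\nu\mu)=\inf_{\varphi\ne0}\ \sup_{\chi}\ \frac{\int\langle\Psi,(-i\alpha\cdot\nabla+\beta-\nu V)\Psi\rangle}{\int|\Psi|^2},\qquad \Psi=\binom\varphi\chi,\quad\varphi,\chi\in C_0^\infty(\mathbb R^3;\mathbb C^2),
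$$
where $\alpha,\beta$ are the Dirac matrices. Suppose that $\nu\mu$ has no atom of mass at least one and that this level exceeds $-1$. It is then the lowest eigenvalue in $(-1,1)$ of the distinguished self-adjoint realization of the operator [ELS1].

Esteban, Lewin and Séré [ELS2, ELS3] conjectured that (HD) holds for every $\mu$, that is,
$$
\lambda_1(\nu\mu)\ge\lambda_1(\nu\delta_0)=\sqrt{1-\nu^2}.\tag{1.1}
$$
Let $\nu_0$ (respectively $\nu_1$) be the supremum of the charges $\nu$ for which $\lambda_1(\nu\mu)>0$ (respectively $>-1$) for all $\mu$. These are the *critical charges*, and the conjecture predicts $\nu_0=\nu_1=1$. The number $\nu_1$ is determined by the best constant in a scale-invariant Hardy inequality [ELS2]. To our knowledge, the best bounds so far were
$$
0.906\approx\frac{2}{\pi/2+2/\pi}\le\nu_0\le\nu_1\le1.
$$
The first of these rests on the sharp inequality for the Brown–Ravenhall operator [EPS, T].

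Our first result is the scale-invariant inequality, in every dimension $n\ge3$ and for potentials larger than the conjectured one. Let $D=\sum_ke_k\partial_k$ be the Dirac operator on $\mathbb R^n$, acting on $\mathbb C^N$-valued functions (see §2).

**Theorem 1.1.** *Let $n\ge3$, let $\mu$ be a Borel probability measure on $\mathbb R^n$, and let $W$ be measurable with $0<W\le\sqrt Q$ a.e. Then*
$$
\int_{\mathbb R^n}\frac{|D\varphi|^2}{W}\,dx\ge\Big(\frac{n-1}2\Big)^2\int_{\mathbb R^n}W|\varphi|^2\,dx,\qquad\forall\varphi\in C_0^\infty(\mathbb R^n;\mathbb C^N).\tag{1.2}
$$
*If $V\le W\le\sqrt Q$, in particular if $W=V$, the constant is sharp for every $\mu$.*

The second result includes the mass.

**Theorem 1.2.** *Let $\mu$ be a Borel probability measure on $\mathbb R^3$.*

(i) *If $4\sqrt3/7\le\nu\le1$, then* (HD) *and* (1.1) *hold.*

(ii) *If $0<\nu<1$, then $\lambda_1(\nu\mu)>0$. Consequently, $\nu_0=\nu_1=1$.*

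Thus no arrangement of nuclei of subcritical total charge can push the lowest eigenvalue down to zero. In physical units this covers total nuclear charges up to $137$, instead of $124$. The problem of the critical charge is thereby settled. We do not prove (1.1) for $\nu<4\sqrt3/7\approx0.9897$.

Both theorems follow from one generic inequality. Call $\mu$ *regular* if it has a smooth compactly supported density. For fixed $x$, write $r=|x-a|$ and $\omega=(x-a)/r$, and let $\mathbb E$ denote integration in $a$ against $\mu$. Define
$$
f=\exp\big(\tfrac12\mathbb E[\log r]\big),\qquad b=\nabla\log f=\tfrac12\mathbb E[\omega/r],\qquad T=I-\mathbb E[\omega\otimes\omega].
$$
For real functions $W,M$ and a vector field $Z$, put
$$
\begin{aligned}
\mathcal R={}&\operatorname{div}Z-|Z|^2+\frac{n-2}2Q+|b|^2+M^2-W^2\\
&+\frac{2(n-2)}{(n-1)^2}\,Z\cdot TZ+\frac2{n-1}\,Z\cdot Tb-\Big|2Mb+\nabla M+\frac{2M}{n-1}TZ\Big|.
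\end{aligned}\tag{1.3}
$$

**Theorem 1.3.** *Let $n\ge3$, let $\mu$ be regular, and let $W,M,Z$ be smooth. Let $\Psi$ be a smooth solution of*
$$
(D+M\beta)\Psi=W\Psi\quad\text{in }\mathbb R^n.\tag{1.4}
$$
*Assume that $u=f\Psi$ satisfies*
$$
\int_{\mathbb R^n}|\nabla u|^2+\Big(\frac1{1+|x|^2}+W^2+M^2+|Z|^2+|\nabla M|+|\operatorname{div}Z|\Big)|u|^2\,dx<\infty.\tag{1.5}
$$
*Then $\int_{\mathbb R^n}\mathcal R\,|u|^2\,dx\le0$.*

By analogy with [KKPZ], we introduce the following notion.

**Definition 1.1.** The couple $(W,M)$ is a *$\mu$-Riccati pair* if there is a smooth vector field $Z$ such that $\mathcal R>0$ on $\mathbb R^n$. Such a field is called *admissible*.

For a Riccati pair, (1.4) has no nonzero solution satisfying (1.5), and a compactness argument turns this into a Hardy inequality. As an illustration, take $n=3$, $M=0$ and $Z=b$. Since $\operatorname{div}b=Q/2$, we obtain
$$
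\mathcal R=Q-W^2+\tfrac32\,b\cdot Tb\ge Q-W^2,
$$
which is the heart of Theorem 1.1.

Two features make the averaging possible. We work with solutions of (1.4) instead of arbitrary test functions, and we weight them by the geometric mean of the distances to the poles. The loss caused by this non-radial weight is then recovered from the remainder term of the one-pole inequality.

Several ingredients have predecessors. The one-pole identity below is a sum-of-squares form of the spin-orbit computation in [DELV]. Splitting a gradient into Dirac and twistor parts is classical in eigenvalue estimates; see Friedrich [F], Hijazi [H] and, in the presence of a distinguished direction, Moroianu and Ornea [MO]. Frank and Loss [FL] applied such a splitting to zero modes. Products of powers of distances were used for scalar multipolar inequalities by Cazacu and Zuazua [CZ].

Section 2 fixes the notation, and Section 3 proves Theorem 1.3. Theorems 1.1 and 1.2 are proved in Sections 4 and 5.

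## 2. Preliminaries

Let $e_1,\dots,e_n$ be skew-Hermitian $N\times N$ matrices with $e_je_k+e_ke_j=-2\delta_{jk}$. A vector $X\in\mathbb R^n$ acts on $\mathbb C^N$ as $\sum X_ke_k$, and $\langle\cdot,\cdot\rangle$ is the real part of the Hermitian product. Thus
$$
\langle Xu,u\rangle=0,\qquad\langle Xu,Yu\rangle=(X\cdot Y)|u|^2.
$$
The operator $D$ is symmetric and $D^2=-\Delta$.

In (1.4), $\beta$ is a Hermitian involution that anticommutes with every $e_k$; it is not needed when $M=0$. For the physical operator, $n=3$, $N=4$ and $e_k=-i\alpha_k$.

Fix a pole $a$. At $x\ne a$, complete $\omega$ to an orthonormal basis $\omega,t_1,\dots,t_{n-1}$, and put
$$
\tau=\sum_it_i\,\partial_{t_i}u,\qquad P_i=\partial_{t_i}u+\frac{t_i\tau}{n-1},\qquad|P|^2=\sum_i|P_i|^2.
$$
Then
$$
Du=\omega\,\partial_\omega u+\tau,\qquad\sum_it_iP_i=0,\qquad|\nabla u|^2=|\partial_\omega u|^2+|P|^2+\frac{|\tau|^2}{n-1}.\tag{2.1}
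$$

For $a=0$, the spin-orbit operator
$$
Lu=r\omega\tau=\sum_{j<k}e_je_k(x_j\partial_k-x_k\partial_j)u
$$
is symmetric on each centered sphere. One has $D=\omega(\partial_r-L/r)$ and $L\omega+\omega L=-(n-1)\omega$. Squaring the first relation and comparing with $D^2=-\Delta$ gives the standard identity
$$
L(L+n-2)=-\Delta_{\mathbb S^{n-1}}.\tag{2.2}
$$

If $\mu$ is regular, then $V,Q,f,b,T$ are smooth, and
$$
f\asymp(1+|x|)^{1/2},\quad V^2\le Q\le\frac C{1+|x|^2},\quad|b|\le\frac V2,\quad0\le T\le I,\quad\operatorname{div}b=\frac{n-2}2Q.\tag{2.3}
$$

General measures are handled by approximation. Every probability measure is a weak limit of regular ones.

**Lemma 2.1.** *Suppose that probability measures $\mu_j$ converge weakly to a probability measure $\mu$. Then $V_j\to V$ and $Q_j\to Q$ in $L^1_{\rm loc}$, hence a.e. along a subsequence. On each compact set, $V_j$ and $Q_j$ have a positive lower bound independent of $j$.*

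*Proof.* Since $n\ge3$, each of the kernels $|x|^{-1}$ and $|x|^{-2}$ is the sum of a bounded continuous function and a function of arbitrarily small $L^1$ norm. This gives the convergence. By tightness, one fixed ball has $\mu_j$-measure at least $1/2$ for every $j$, which gives the lower bound. ∎

## 3. Proof of the generic inequality

For each pole $a$, consider the nonnegative quadratic form
$$
\mathcal K_a(u)=|\partial_\omega u|^2+\frac{n-1}{n-2}|P|^2.
$$

**Lemma 3.1.** *If $\nabla u$ and $u/(1+|x|)$ belong to $L^2$, then for every $a\in\mathbb R^n$,*
$$
\int_{\mathbb R^n}\Big(\mathcal K_a(u)+\frac{n-2}2\frac{|u|^2}{r^2}+\frac{\langle\omega u,Du\rangle}r-|Du|^2\Big)dx=0.\tag{3.1}
$$

*Proof.* Such a function is a limit of $C_0^\infty$ functions in the norm $\|\nabla u\|_2$. By the scalar Hardy inequality, every term in (3.1) is continuous in this norm. We may therefore assume $u\in C_0^\infty$.

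Test (2.2) with $u/r^2$, use $|Lu|=r|\tau|$, and divide by $n-2$. This gives
$$
\int\Big(\frac{|P|^2}{n-2}-\frac{|\tau|^2}{n-1}-\frac{\langle u,\omega\tau\rangle}r\Big)dx=0.
$$
Add the identity $\int(|\nabla u|^2-|Du|^2)\,dx=0$. By (2.1), the terms containing $|\tau|^2$ cancel. Finally, $\omega\tau=\omega Du+\partial_\omega u$, and
$$
\int\frac{\langle u,\partial_\omega u\rangle}r\,dx=-\frac{n-2}2\int\frac{|u|^2}{r^2}\,dx.
$$
Since $\omega$ is skew-Hermitian, (3.1) follows. ∎

The form $\mathcal K_a$ does not control $\tau$. It does control the whole gradient of $|u|^2$ once $Du$ is known, as the next lemma shows.

**Lemma 3.2.** *Let $Z\in\mathbb R^n$ and $Z^\top=Z-(Z\cdot\omega)\omega$. At every point $x\neq a$,*
$$
\mathcal K_a(u)+Z\cdot\nabla|u|^2\ge\Big(-|Z|^2+\frac{2(n-2)}{(n-1)^2}|Z^\top|^2\Big)|u|^2+\frac2{n-1}\langle Z^\top u,Du\rangle.\tag{3.2}
$$

*Proof.* Write $Z^\top=\sum Z_it_i$. By (2.1),
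$$
\partial_{t_i}u=P_i-\frac{t_i(Du-\omega\,\partial_\omega u)}{n-1}.
$$
Using also $\sum t_iP_i=0$, we obtain
$$
Z\cdot\nabla|u|^2=2\langle\xi,\partial_\omega u\rangle+2\sum_i\langle\xi_i,P_i\rangle+\frac2{n-1}\langle Z^\top u,Du\rangle,
$$
where
$$
\xi=(Z\cdot\omega)u+\frac{\omega Z^\top u}{n-1},\qquad\xi_i=Z_iu+\frac{t_iZ^\top u}{n-1}.
$$
The matrix $\omega Z^\top$ is skew-Hermitian with square $-|Z^\top|^2$. Hence
$$
|\xi|^2=\Big((Z\cdot\omega)^2+\frac{|Z^\top|^2}{(n-1)^2}\Big)|u|^2,\qquad\sum_i|\xi_i|^2=\frac{n-2}{n-1}|Z^\top|^2|u|^2.
$$
Completing the squares in $\partial_\omega u$ and $P$ bounds the left side of (3.2) from below by
$$
-|\xi|^2-\frac{n-2}{n-1}\sum_i|\xi_i|^2+\frac2{n-1}\langle Z^\top u,Du\rangle.
$$
This equals the right side, because $(n-1)^2-1-(n-2)^2=2(n-2)$. ∎

*Proof of Theorem 1.3.* The function $u=f\Psi$ solves
$$
Du=(W-M\beta+b)u.
$$
Put $\rho=|u|^2$, and define the vector field $J$ by $J_k=\langle u,e_k\beta u\rangle$; if $M=0$, all terms containing $J$ are omitted. For a unit vector $X$, the matrix $X\beta$ is a Hermitian involution. Therefore $|J|\le\rho$.

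The equation gives, for every vector $X$,
$$
\langle Xu,Du\rangle=X\cdot(\rho b+MJ).\tag{3.3}
$$
It also gives
$$
|Du|^2=(W^2+M^2+|b|^2)\rho-2WM\langle u,\beta u\rangle+2Mb\cdot J
$$
and
$$
\operatorname{div}J=-2\langle\beta u,Du\rangle=-2W\langle u,\beta u\rangle+2M\rho+2b\cdot J.
$$
Combining the last two relations,
$$
|Du|^2=(W^2-M^2+|b|^2)\rho+M\operatorname{div}J.\tag{3.4}
$$

Now integrate (3.1) with respect to $\mu$. By (3.3),
$$
\mathbb E\big[\langle\omega u,Du\rangle/r\big]=2b\cdot(\rho b+MJ).
$$
By (1.5) and a standard cutoff, $\int\operatorname{div}(MJ)=\int\operatorname{div}(\rho Z)=0$. Together with (3.4), this yields
$$
\int\Big\{\mathbb E[\mathcal K_a(u)]+Z\cdot\nabla\rho+\Big(\operatorname{div}Z+\frac{n-2}2Q+|b|^2+M^2-W^2\Big)\rho+(2Mb+\nabla M)\cdot J\Big\}dx=0.\tag{3.5}
$$

Apply Lemma 3.2 for every pole with the same vector $Z(x)$, and average. Since $\mathbb E[Z^\top]=TZ$ and $\mathbb E|Z^\top|^2=Z\cdot TZ$, relation (3.3) gives
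$$
\mathbb E[\mathcal K_a(u)]+Z\cdot\nabla\rho\ge\Big(-|Z|^2+\frac{2(n-2)}{(n-1)^2}Z\cdot TZ\Big)\rho+\frac2{n-1}TZ\cdot(\rho b+MJ).
$$
As $|J|\le\rho$, the integrand in (3.5) is at least $\mathcal R\rho$. ∎

## 4. Applications I: the sharp multipolar Hardy inequality

**Proposition 4.1.** *Let $\mu$ be regular, and let $W$ be smooth with $W^2<\frac{(n-1)^2}4Q$. Then $(W,0)$ is a $\mu$-Riccati pair, and $Z=(n-2)b$ is admissible.*

*Proof.* The terms of (1.3) containing $T$ are nonnegative. By (2.3) and $|b|^2\le Q/4$,
$$
\mathcal R\ge\frac{(n-1)(n-2)}2Q-(n-1)(n-3)|b|^2-W^2\ge\frac{(n-1)^2}4Q-W^2>0.\qquad∎
$$

*Proof of Theorem 1.1.* By monotonicity it suffices to prove (1.2) for $W=\sqrt Q$. By Lemma 2.1, dominated convergence on the left and Fatou's lemma on the right, we may assume that $\mu$ is regular.

Fix $\varphi$, and choose $\eta\in C_0^\infty$ with $0\le\eta\le1$ and $\eta=1$ on $\operatorname{supp}\varphi$. Set
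$$
w=\Big(\frac{n-1}2\Big)^{1/2}\eta\,Q^{1/4},\qquad K=wD^{-1}w.
$$
Here $D^{-1}$ is convolution with the fundamental solution of $D$, which is homogeneous of degree $1-n$. The operator $K$ is compact and self-adjoint on $L^2$.

We claim that $\|K\|\le1$. Suppose that $Kg=\Lambda g$ with $|\Lambda|>1$, and put $\Psi=D^{-1}(wg)$. Then $w\Psi=\Lambda g$ and
$$
D\Psi=\Lambda^{-1}w^2\Psi.
$$
The function $\Psi$ is smooth by elliptic regularity, and $\Psi=O(|x|^{1-n})$, $\nabla\Psi=O(|x|^{-n})$ at infinity. Hence (1.5) holds with $M=0$, $Z=(n-2)b$ and the potential $\Lambda^{-1}w^2$. Proposition 4.1 and Theorem 1.3 force $\Psi=0$, so $g=0$. This proves the claim.

Since $w\varphi=K(w^{-1}D\varphi)$, we conclude that $\int w^2|\varphi|^2\le\int w^{-2}|D\varphi|^2$. This is (1.2).

For sharpness, let $V\le W\le\sqrt Q$, and suppose that (1.2) holds with a constant $C$. By scaling, it also holds with the weight $RW(Rx)$. As $R\to\infty$, the correspondingly rescaled measures converge weakly to $\delta_0$. Lemma 2.1 then gives
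$$
\int|x||D\varphi|^2\,dx\ge C\int\frac{|\varphi|^2}{|x|}\,dx.
$$
Take $\varphi=|x|^{-(n-1)/2}h(\log|x|)\,\zeta$, with $h\in C_0^\infty(\mathbb R)$ real and $\zeta$ a constant spinor. The inequality becomes
$$
\int_{\mathbb R}\Big(h'^2+\frac{(n-1)^2}4h^2\Big)\ge C\int_{\mathbb R}h^2.
$$
Therefore $C\le(n-1)^2/4$. ∎

## 5. Applications II: the Hardy–Dirac inequality with mass

In this section $n=3$, so that
$$
\mathcal R=\operatorname{div}Z-|Z|^2+\tfrac12Q+|b|^2+M^2-W^2+\tfrac12Z\cdot TZ+Z\cdot Tb-|2Mb+\nabla M+MTZ|.\tag{5.1}
$$
Rescaling the two components of the Dirac spinor by constants transforms the Dirac–Coulomb equation at energy $\lambda=\sqrt{1-\nu^2}$ into (1.4), with $W=V$ and $M=\nu-\lambda V$. We first show that this is a Riccati pair.

### 5.1. The Riccati pair

**Proposition 5.1.** *Let $\mu$ be regular, $\kappa\ge0$ and $0\le\lambda\le1/7$. Then $(V,\kappa-\lambda V)$ is a $\mu$-Riccati pair. More precisely, there is a smooth bounded field $Z$ with bounded divergence such that*
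$$
\mathcal R\ge\frac7{192}(Q-V^2)>0.
$$

*Proof.* **Step 1: moments.** Put
$$
m=\mathbb E[\omega],\qquad s=|m|,\qquad q=1-s^2,\qquad v=\sqrt{Q-V^2},
$$
$$
c=\mathbb E[(r^{-1}-V)\omega],\qquad d=\mathbb E[(r^{-1}-V)^2\omega].
$$
Since $\mu$ has a density, $v>0$ everywhere. We have $\operatorname{div}m=2V$ and
$$
2b=Vm+c,\qquad\nabla V=-d-2Vc-V^2m,\qquad|c|\le v\sqrt q,\qquad|d|\le v^2.\tag{5.2}
$$
The bound on $c$ is the Cauchy–Schwarz inequality, because $c=\mathbb E[(r^{-1}-V)(\omega-m)]$ and $\mathbb E|\omega-m|^2=q$.

The covariance matrix $\Sigma$ of $\omega$ has trace $q$, so $0\le qI-\Sigma\le qI$. Moreover, $Tm=(qI-\Sigma)m$. With $y=\sqrt{m\cdot Tm}$, it follows that
$$
y\le s\sqrt q,\qquad|Tm|\le y\sqrt q\le sq\le\min\{q,\,2(1-s)\}.\tag{5.3}
$$

**Step 2: the field.** Let
$$
\theta=\frac{1-4\lambda}{1+2\lambda}\in\Big[\frac13,1\Big],\qquad\varepsilon=(1+\theta)\lambda,\qquad z=\frac12-\lambda.
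$$
These numbers satisfy $\theta/2+\varepsilon=z$. Define
$$
Y=\theta b+\varepsilon Vm=zVm+\frac\theta2c,\qquad Z=Y+\kappa m.
$$
Expand (5.1) in powers of $\kappa$, and apply the triangle inequality to its last term. We get $\mathcal R\ge\mathcal R_0+\kappa\mathcal R_1+\kappa^2\mathcal R_2$, where
$$
\begin{aligned}
\mathcal R_2&=q+\tfrac12y^2-|Tm|,\\
\mathcal R_1&=2(1-\lambda)V-2Y\cdot m+(Y+b)\cdot Tm-|2b+TY-\lambda VTm|,\\
\mathcal R_0&=S+\tfrac12Y\cdot TY+Y\cdot Tb-\lambda|2Vb+\nabla V+VTY|,
\end{aligned}
$$
and
$$
S=\operatorname{div}Y-|Y|^2+\tfrac12Q+|b|^2-(1-\lambda^2)V^2.
$$

**Step 3: the terms containing $\kappa$.** By (5.3),
$$
\mathcal R_2\ge q+\tfrac12y^2-y\sqrt q\ge\tfrac12q.
$$
Since $0\le T\le I$ and $\theta\ge1/3$, the matrix $(1+\theta)T-2\theta I$ has norm at most $2\theta$. As $|b|\le V/2$,
$$
-2Y\cdot m+(Y+b)\cdot Tm=b\cdot\big((1+\theta)T-2\theta I\big)m-2\varepsilon Vs^2+\varepsilon Vy^2\ge-\theta Vs-2\varepsilon Vs^2.
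$$
Next, $TY-\lambda VTm=(\frac\theta2+\theta\lambda)VTm+\frac\theta2Tc$. So (5.3) gives
$$
|2b+TY-\lambda VTm|\le V+\theta V(1-s)+\theta\lambda Vq+\tfrac\theta2|c|.
$$
Using $1-2\lambda=\theta+2\varepsilon$, we obtain
$$
\mathcal R_1\ge(2\varepsilon-\theta\lambda)Vq-\tfrac\theta2|c|\ge-\tfrac\theta2v\sqrt q.
$$
Consequently,
$$
\kappa\mathcal R_1+\kappa^2\mathcal R_2\ge-\frac{\theta^2}8v^2\ge-\frac\theta8v^2.\tag{5.4}
$$

**Step 4: the term $\mathcal R_0$.** By (5.2),
$$
\operatorname{div}Y=\tfrac\theta2Q+\varepsilon\big(2V^2-d\cdot m-2Vc\cdot m-V^2s^2\big),
$$
$$
|b|^2-|Y|^2=\lambda(1-\lambda)V^2s^2+\big(\tfrac12-\theta z\big)Vc\cdot m+\tfrac14(1-\theta^2)|c|^2.
$$
The parameters satisfy $\frac12-\theta z=2\varepsilon$, so the terms containing $c\cdot m$ cancel. Since $\frac{1+\theta}2-\varepsilon=\theta+\lambda$, we find
$$
\begin{aligned}
S&=\tfrac{1+\theta}2v^2-\varepsilon\,d\cdot m+\lambda(\theta+\lambda)qV^2+\tfrac14(1-\theta^2)|c|^2\\
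&\ge(\theta+\lambda)v^2+\lambda(\theta+\lambda)qV^2.
\end{aligned}\tag{5.5}
$$

Put $X=\sqrt{Y\cdot TY}$. The triangle inequality for the seminorm defined by $T$ gives $zVy\le X+\frac\theta2|c|$. Furthermore,
$$
2Vb+\nabla V+VTY=-d-V\big(I-\tfrac\theta2T\big)c+zV^2Tm.
$$
Thus, by (5.2), (5.3) and $q\le1$,
$$
|2Vb+\nabla V+VTY|\le v^2+\big(1+\tfrac\theta2\big)vV\sqrt q+XV\sqrt q.\tag{5.6}
$$
From $b=(Y-\varepsilon Vm)/\theta$ and $y\le\sqrt q$, we get
$$
\begin{aligned}
\tfrac12Y\cdot TY+Y\cdot Tb-\lambda XV\sqrt q
&\ge\frac{2+\theta}{2\theta}X^2-\frac{\lambda(1+2\theta)}\theta XV\sqrt q\\
&\ge-\frac{(1+2\theta)^2}{2\theta(2+\theta)}\lambda^2qV^2\ \ge\ -2\lambda^2qV^2.
\end{aligned}\tag{5.7}
$$
The last inequality is equivalent to $\theta\ge1/4$. Combining (5.5)–(5.7),
$$
\mathcal R_0\ge\theta v^2-\lambda\big(1+\tfrac\theta2\big)vV\sqrt q+\lambda(\theta-\lambda)qV^2.
$$

**Step 5: conclusion.** Since $\theta\ge1/3$ and $\lambda\le1/7$, we have $1+\theta/2\le7\theta/2$ and $\theta-\lambda\ge4\theta/7$. Add (5.4) and minimize over the value of $V\sqrt q$:
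$$
\mathcal R\ge\theta\Big(\frac78v^2-\frac72\lambda vV\sqrt q+\frac47\lambda qV^2\Big)\ge\theta\Big(\frac78-\frac{343}{64}\lambda\Big)v^2\ge\frac7{192}v^2.\qquad∎
$$

### 5.2. The inequality

**Theorem 5.1.** *Let $\mu$ be a Borel probability measure on $\mathbb R^3$, $\kappa>0$ and $0\le\lambda\le1/7$. Then, for every $\varphi\in C_0^\infty(\mathbb R^3;\mathbb C^2)$,*
$$
\int_{\mathbb R^3}\frac{|\sigma\cdot\nabla\varphi|^2}{\kappa+(1-\lambda)V}\,dx+\kappa\int_{\mathbb R^3}|\varphi|^2\,dx\ge(1+\lambda)\int_{\mathbb R^3}V|\varphi|^2\,dx.\tag{5.8}
$$

*Proof.* By Lemma 2.1 we may assume that $\mu$ is regular. The left side of (5.8) is then the square of a Hilbert norm equivalent to the $H^1$ norm. The right side is weakly continuous on $H^1$, since $V$ is bounded and tends to zero at infinity.

Let $\Lambda(\kappa)$ be the supremum, over $H^1\setminus\{0\}$, of the right side divided by the left side. This supremum is attained. For $\kappa\le\kappa'$, the corresponding left sides are comparable within the factor $\kappa'/\kappa$, so $\Lambda$ is continuous. Also $\Lambda(\kappa)\le2\|V\|_\infty/\kappa$. Hence, if (5.8) fails for some value of the parameter, there is $\kappa>0$ with $\Lambda(\kappa)=1$.

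Let $\varphi$ be a maximizer for this $\kappa$, and set
$$
\chi=\frac{-i\sigma\cdot\nabla\varphi}{\kappa+(1-\lambda)V},\qquad\Psi=\binom\varphi\chi.
$$
The Euler–Lagrange equation is $-i\sigma\cdot\nabla\chi=((1+\lambda)V-\kappa)\varphi$. Therefore, with $D=-i\alpha\cdot\nabla$,
$$
(D+\kappa\beta)\Psi=(1+\lambda\beta)V\Psi.
$$
This is (1.4) with $W=V$ and $M=\kappa-\lambda V$. Since $\Psi\in L^2$, it belongs to $H^1$ and is smooth.

To verify (1.5), put $f_R=\min\{f,R\}$. Then
$$
\|\nabla(f_R\Psi)\|_2^2+\kappa^2\|f_R\Psi\|_2^2=\|(D+\kappa\beta)(f_R\Psi)\|_2^2=\|(1+\lambda\beta)Vf_R\Psi+(\nabla f_R)\Psi\|_2^2.
$$
By (2.3), $Vf$ and $\nabla f$ are bounded, so the right side is bounded independently of $R$. Hence $f\Psi\in H^1$. All the coefficients in (1.5) are bounded, so that condition holds.

Theorem 1.3 and Proposition 5.1 now give $\Psi=0$, a contradiction. ∎

### 5.3. The critical charge

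*Proof of Theorem 1.2.* (i) The condition $4\sqrt3/7\le\nu\le1$ means that $\lambda=\sqrt{1-\nu^2}\in[0,1/7]$. Since $\nu^2=(1-\lambda)(1+\lambda)$,
$$
1+\lambda+\nu V=\frac\nu{1-\lambda}\big(\nu+(1-\lambda)V\big),\qquad1-\lambda-\nu V=\frac{1-\lambda}\nu\big(\nu-(1+\lambda)V\big).
$$
Thus (HD) is (5.8) with $\kappa=\nu$, multiplied by $(1-\lambda)/\nu$.

For $\ell>-1$, let $F_\ell(\varphi)$ be the left side of (HD) with $\ell$ in place of $\lambda$. Completing the square in $\chi$, and using the density of $C_0^\infty$ in $L^2((1+\ell+\nu V)\,dx)$, we get
$$
\sup_\chi\int\big\langle\Psi,(-i\alpha\cdot\nabla+\beta-\nu V-\ell)\Psi\big\rangle\,dx=F_\ell(\varphi).
$$
If $\varphi\ne0$ and $-1<\ell<\lambda$, then $F_\ell(\varphi)>F_\lambda(\varphi)\ge0$. Therefore $\lambda_1(\nu\mu)\ge\ell$. Letting $\ell\uparrow\lambda$ proves (1.1).

(ii) The level $\lambda_1(\nu\mu)$ is nonincreasing in $\nu$. By (i),
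$$
\lambda_1(\nu\mu)\ge\min\Big\{\frac17,\sqrt{1-\nu^2}\Big\}>0,\qquad0<\nu<1.
$$
Hence $\nu_0\ge1$. The reverse bounds $\nu_0\le\nu_1\le1$ come from the point nucleus, as recalled in the Introduction. ∎

**Remark 5.1.** (a) It is proved in [ELS2] that, for $\nu<\nu_1$, the infimum of $\lambda_1(\nu\mu)$ over $\mu$ is attained by a measure concentrated on a compact set of Lebesgue measure zero. By Theorem 1.2, this result applies to every $\nu<1$.

(b) The restriction $\lambda\le1/7$ enters only through Proposition 5.1, and we do not claim that it is optimal for our method. Conjecture (1.1) remains open here for $0<\nu<4\sqrt3/7$.
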